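# Irrational cubic hypersurfaces of every dimension over local fields, global fields and $\mathbf C(t)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field that has a discrete valuation, we construct, in every dimension $n\ge2$, smooth cubic hypersurfaces that are unirational but not rational, and not even ruled. This applies to $\mathbf C(t)$, to all $p$-adic fields and to all global fields. The generic member of a very general pencil of complex cubics of any dimension $n\ge 2$ is irrational over $\mathbf C(t)$. Over every number field, and in every dimension $n\ge4$, there are infinitely many pairwise non-birational smooth cubics that are stably rational but not rational. The proof refines Matsusaka's specialization theorem for components of high multiplicity and then applies a parity argument.

## 1. Introduction

A variety over a field $K$ is *ruled over $K$* if it is $K$-birational to $Y\times\mathbf P^1$ for some $K$-variety $Y$. A $K$-rational variety of positive dimension is ruled.

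A smooth cubic hypersurface of dimension $n\ge2$ with a $K$-point is $K$-unirational [Ko]. The basic question is whether, over a given field $K$, such a cubic can be irrational when $n$ is large.

### Previous results

Over $\mathbf C$, smooth cubic threefolds are irrational (Clemens–Griffiths [CG]), and very general ones are not stably rational (Engel–de Gaay Fortman–Schreieder [EGS]). Very general cubic fourfolds are irrational (Katzarkov–Kontsevich–Pantev–Yu [KKPY]; see also [Gu]). No smooth complex cubic of dimension at least $5$ is known to be irrational. In contrast, very general hypersurfaces of degree at least $4$ are now known to be stably irrational in every dimension (Hotchkiss [Ho]; Böhning–von Bothmer–Pirutka–Zhang [BBPZ]).

Colliot-Thélène [CT] studied the question over non-closed fields. The following examples of smooth, stably irrational cubics with a rational point are known.

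- Over subfields of $\mathbf R$, they exist in every dimension, because the real locus can be disconnected [CT, §1].
- Over $p$-adic fields and number fields, they exist in dimension $3$ (Colliot-Thélène–Pirutka [CTP]).
- Over fields of Laurent series, Chatzistamatiou–Levine [CL] and Colliot-Thélène [CT] give further examples, whose dimension is bounded in terms of the field. Over $\mathbf C((t_1))\cdots((t_s))$ the dimension is at most $\max(s+1,\,2^{s-1}-1)$; see [CT, §5].

To my knowledge, no irrational smooth cubic of dimension at least $5$ with a rational point was known over $\mathbf C(t)$, a $p$-adic field, a totally imaginary number field, or a global function field.

In the other direction, Tschinkel and Zhang [TZ] constructed stably rational smooth cubics over $\mathbf Q$ in every dimension $n\ge3$. For $n=3$ these are irrational by [CG].

### New results

**Theorem A.** *Let $K$ be a field, of any characteristic, that has a discrete valuation. For all $d\ge3$ and $n\ge2$, there is a smooth hypersurface $X\subset\mathbf P^{n+1}_K$ of degree $d$ that has a $K$-point and is not ruled over $K$. In particular, there are smooth cubics of every dimension $n\ge2$ that are $K$-unirational but not $K$-rational.*

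This covers all non-archimedean local fields, all infinite finitely generated fields, and all function fields of positive-dimensional varieties.

The examples are explicit. For instance, the smooth cubic $n$-fold
$$
y_0^3+y_1^3+y_2^3+t\,y_0x_1^2+x_1x_2^2+x_2x_3^2+\cdots+x_{n-2}x_{n-1}^2=0 \tag{1}
$$
is not ruled over $\mathbf C((t))$. If $t=p\ne3$ is a prime, it is not ruled over $\mathbf Q_p$, nor over its maximal unramified extension. The same holds for every integral cubic form congruent to (1) modulo $p^2$. So, in each dimension, a positive proportion of all cubic forms over $\mathbf Z$ define hypersurfaces that are irrational over $\mathbf Q_p^{\mathrm{ur}}$.

Over $\mathbf C(t)$, irrationality is the general behaviour.

**Theorem B.** *Let $k$ be an uncountable algebraically closed field, and let $d\ge3$, $n\ge2$ and $b\ge1$. Let $F_0,\dots,F_b$ be very general forms of degree $d$ in $n+2$ variables over $k$. Then the hypersurface $F_0+tF_1+\cdots+t^bF_b=0$ is not ruled over $k(t)$.*

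In particular, no Cremona transformation takes a very general pencil of cubics in $\mathbf P^{n+1}_{\mathbf C}$ to a pencil of hyperplanes.

Our obstruction is not a stable invariant. Combined with [TZ], it separates rationality from stable rationality for cubics of every dimension $n\ge4$.

**Theorem C.** *Let $n\ge4$. Let $K$ be a field of characteristic $0$ with a discrete valuation of residue characteristic different from $2$ and $3$, and let $t$ be a uniformizer. Then the cubic $Y_t\subset\mathbf P^{n+1}_K$ given by*
$$
(y_4-2y_3)y_1^2+3(y_4+2y_3)y_2^2+3y_3^2y_4-y_4^3+y_0^3+t\,y_0x_1^2+\sum_{i=2}^{n-3}x_{i-1}x_i^2=0
$$
*is smooth and stably rational over $K$, but not ruled over $K$.*

*If $K$ is a number field, the cubics $Y_p$, for primes $p\ge5$ unramified in $K$, are pairwise non-birational over $K$.*

These theorems do not decide the rationality of high-dimensional cubics over $\mathbf C$ or over finite fields. They also leave open the existence of *stably* irrational cubics of every dimension over $\mathbf C(t)$ or $\mathbf Q_p$.

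### The method

Matsusaka's theorem [Ma] says that ruledness passes from a generic fibre to the components of a special fibre. The cubic (1) has a model with a component of multiplicity $N=2^{n-1}$. This component is rational, so Matsusaka's theorem gives no obstruction.

However, the function field $L$ of the component carries more information: the leading coefficient of $t$ is a class $u\in L^*/L^{*N}$. We show that if the generic fibre is ruled, then $L$ has a ruling in which $u$ is a monomial in the coordinate of $\mathbf P^1$. Such a ruling has two distinguished sections, $0$ and $\infty$. It follows that a certain intrinsically defined set of valuations of $L$ has zero or two elements. For (1), an induction shows that this set has exactly one element. No resolution of singularities is needed.

The construction was suggested by equivariant birational geometry. Over $\mathbf C((t))$, the cubic (1) is the twist of a complex cubic by a cyclic group of order $N$, whose subgroups fix a flag of successive divisors. Fixed loci of this kind are recorded by the symbols of Kontsevich–Pestun–Tschinkel and their comultiplication [KPT], and by the Burnside groups of Kresch–Tschinkel [KT]. The relation between cyclic actions and their twists over $\mathbf C(t)$ is also considered in [CKK, Appendix A]. We use no results from these papers.

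## 2. Ruled pairs

Discrete valuations are normalized to have value group $\mathbf Z$. We write $\mathcal O_v$ and $\kappa(v)$ for the valuation ring and residue field of $v$, and $\kappa(A)$ for the residue field of a local ring $A$. If $M$ is a subfield, $\kappa(v|_M)$ is the residue field of the restriction of $v$ to $M$.

**Definition 2.1.** Let $L/k$ be a field extension, $u\in L^*$ and $N\ge1$. The pair $(L,u)$ is *$N$-ruled over $k$* if there are an intermediate field $k\subset M\subset L$ and an element $T$, transcendental over $M$, such that
$$
L=M(T),\qquad u\in M^*\cdot T^{\mathbf Z}\cdot L^{*N}.
$$

This depends only on the class of $u$ modulo $L^{*N}$. For $N=1$ it says that $L$ is ruled over $k$.

Let $v$ be a discrete valuation of $L$ with $N\mid v(u)$, and let $\pi$ be a uniformizer. Define
$$
u_v=\overline{u\,\pi^{-v(u)}}\ \in\ \kappa(v)^*/\kappa(v)^{*N}.
$$
This class is independent of $\pi$, and depends only on $u$ modulo $L^{*N}$.

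Let $A$ be a regular local ring. We call an element of its fraction field *monomial in $A$* if it is a unit times a Laurent monomial in some regular system of parameters. The next lemma is the Zariski–Abhyankar argument that exceptional divisors are ruled [Ab], with a monomial carried along.

**Lemma 2.2.** *Let $A$ be a regular local ring of dimension $c\ge2$ with fraction field $L$, and let $u\in L^*$ be monomial in $A$. Let $v$ be a discrete valuation of $L$ dominating $A$, with*
$$
\operatorname{trdeg}\bigl(\kappa(v)/\kappa(A)\bigr)\ge c-1 .
$$
*If $N\mid v(u)$, then $(\kappa(v),u_v)$ is $N$-ruled over $\kappa(A)$.*

*Proof.* Write $u=\varepsilon\prod s_i^{a_i}$, where $\varepsilon$ is a unit and $s_1,\dots,s_c$ is a regular system of parameters. Number the parameters so that $v(s_1)$ is minimal, and put $T_i=s_i/s_1$. Let $A_1$ be the localization of $A[T_2,\dots,T_c]$ at the centre of $v$.

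The quotient $A[T_2,\dots,T_c]/(s_1)$ is the polynomial ring over $\kappa(A)$ in the images of the $T_i$. Hence $A_1$ is regular of positive dimension, and
$$
\dim A_1+\operatorname{trdeg}\bigl(\kappa(A_1)/\kappa(A)\bigr)=c. \tag{2}
$$
Moreover $s_1$, together with those $T_i$ that are not units in $A_1$, is part of a regular system of parameters. So $u$ is monomial in $A_1$. Repeat this construction as long as the dimension is at least $2$, obtaining $A=A_0\subset A_1\subset\cdots$.

Suppose the process never stops. We claim that every $h\in\mathcal O_v$ then lies in some $A_j$. Write $h=a/b$ with $a,b\in A_j$. If $v(b)>0$, then $a$ and $b$ lie in the maximal ideal of $A_j$, which becomes principal in $A_{j+1}$. Dividing both by a generator lowers $v(b)$. After finitely many steps $b$ is a unit, which proves the claim.

Apply the claim to $c-1$ elements whose residues are algebraically independent over $\kappa(A)$. By (2), iterated, some $A_j$ has dimension at most $1$. This is a contradiction.

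So the last ring in the sequence is a discrete valuation ring, and it equals $\mathcal O_v$. Replacing $A$ by the preceding ring only enlarges $\kappa(A)$, so we may assume $A_1=\mathcal O_v$. Then $s_1$ is a uniformizer, the field $\kappa(v)=\kappa(A)(\bar T_2,\dots,\bar T_c)$ is purely transcendental of degree $c-1$, and
$$
u_v=\bar\varepsilon\,\bar T_2^{\,a_2}\cdots\bar T_c^{\,a_c}.
$$
Take $T=\bar T_c$ in Definition 2.1. ∎

We deduce a version for pairs of the ruled residue theorem (compare [Oh]).

**Lemma 2.3.** *Let $L=M(T)$ with $T$ transcendental over $M$, and let $u\in M^*T^{\mathbf Z}$. Let $v$ be a discrete valuation of $L$ that is nontrivial on $M$, and suppose $\kappa(v)$ is transcendental over $\kappa(v|_M)$. If $N\mid v(u)$, then $(\kappa(v),u_v)$ is $N$-ruled over $\kappa(v|_M)$.*

*Proof.* Replacing $T$ by $T^{-1}$ if necessary, assume $v(T)\ge0$. The ring $R=\mathcal O_v\cap M$ is a discrete valuation ring. Let $\varpi$ be a uniformizer of $R$, and write $u=\varepsilon\varpi^aT^b$ with $\varepsilon\in R^*$. The centre $\mathfrak q$ of $v$ on $R[T]$ contains $\varpi$.

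If $\mathfrak q=(\varpi)$, then $\mathcal O_v=R[T]_{(\varpi)}$. So $\kappa(v)=\kappa(R)(\bar T)$ and $u_v=\bar\varepsilon\,\bar T^{\,b}$, as required.

Otherwise $A=R[T]_{\mathfrak q}$ is regular of dimension $2$, and $\kappa(A)$ is finite over $\kappa(R)$. The element $\varpi$ is part of a regular system of parameters of $A$. Either $T$ is a unit, or $(\varpi,T)$ is such a system. Thus $u$ is monomial in $A$, and Lemma 2.2 applies. ∎

The first consequence refines Matsusaka's theorem, which is the case $N=1$.

**Proposition 2.4.** *Let $\nu$ be a discrete valuation of a field $K$, with residue field $k$. Let $F/K$ be a finitely generated extension of transcendence degree $n$. Let $w$ be a discrete valuation of $F$ that restricts to a positive multiple of $\nu$ and satisfies $\operatorname{trdeg}(\kappa(w)/k)=n$.*

*If $F$ is ruled over $K$, then $(\kappa(w),t_w)$ is $N$-ruled over $k$ for every $t\in K^*$ and every $N\ge1$ dividing $w(t)$.*

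*Proof.* Write $F=M(T)$ with $K\subset M$. Then $w$ is nontrivial on $M$, and
$$
\operatorname{trdeg}\bigl(\kappa(w|_M)/k\bigr)\le\operatorname{trdeg}(M/K)=n-1.
$$
Since $t\in M^*$, Lemma 2.3 applies. ∎

The second consequence is the parity obstruction. A *prime divisor* of a finitely generated extension $L/k$ is a discrete valuation $v$ of $L$, trivial on $k$, with $\operatorname{trdeg}(\kappa(v)/k)=\operatorname{trdeg}(L/k)-1$.

**Proposition 2.5.** *Let $L/k$ be finitely generated, and let $u\in L^*$, $N\ge1$ and $q\ge2$. Let $\mathcal D$ be the set of prime divisors $v$ of $L/k$ such that*

1. *$v(u)$ is divisible by $N$ but not by $qN$, and*
2. *$(\kappa(v),u_v)$ is not $N$-ruled over $k$.*

*If $(L,u)$ is $qN$-ruled over $k$, then $\mathcal D$ has either zero or two elements.*

*Proof.* Multiplying $u$ by a $qN$-th power does not change $\mathcal D$. So we may assume that $L=M(T)$ and $u=u'T^b$, with $k\subset M$ and $u'\in M^*$.

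Let $v\in\mathcal D$. If $v$ were nontrivial on $M$, then
$$
\operatorname{trdeg}\bigl(\kappa(v|_M)/k\bigr)\le\operatorname{trdeg}(M/k)-1<\operatorname{trdeg}\bigl(\kappa(v)/k\bigr),
$$
and Lemma 2.3 would contradict condition 2. Hence $v$ is trivial on $M$, and corresponds to a closed point of $\mathbf P^1_M$. Condition 1 gives $v(u)\ne0$, so this point is $0$ or $\infty$.

The valuations at $0$ and $\infty$ are prime divisors of $L/k$. Their values on $u$ are $b$ and $-b$, so condition 1 holds for both or for neither. When it holds, both residue pairs are $(M,u')$. So condition 2 also holds for both or for neither. ∎

## 3. Pairs that are not ruled

Fix $d\ge3$ and $r\ge1$, and put $q=d-1$. Let $k$ be a field, and let $g\in k[y_0,\dots,y_{r+1}]$ be a form of degree $d$ satisfying:

> **(G)** The hypersurface $Z=\{g=0\}\subset\mathbf P^{r+1}_k$ is smooth, meets the hyperplane $y_0=0$ transversally, and is not ruled over $k$.

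For $m\ge0$, let $L_m$ be the function field of the affine variety
$$
g(1,y_1,\dots,y_{r+1})+z_1+\cdots+z_m=0,
$$
and put
$$
u_m=\prod_{i=1}^m z_i^{(-q)^{i-1}}\in L_m^*.
$$
Thus $L_0=k(Z)$ and $u_0=1$. For $m\ge1$, the field $L_m$ is purely transcendental of degree $r+m$ over $k$.

**Proposition 3.1.** *For every $m\ge0$, the pair $(L_m,u_m)$ is not $q^m$-ruled over $k$.*

*Proof.* We use induction on $m$. The case $m=0$ is part of (G). Let $m\ge1$ and $N=q^{m-1}$. By Proposition 2.5, it suffices to show that the set $\mathcal D$ attached to $(L_m,u_m)$ has exactly one element.

*Step 1: a smooth projective model.* Consider the bundle of lines in $\mathcal O\oplus\mathcal O(d)^{\oplus m}$ over $\mathbf P^{r+1}$, with fibre coordinates $[\zeta_0:\zeta_1:\dots:\zeta_m]$. Let $V_m$ be the hypersurface
$$
\zeta_0\,g(y)+\zeta_1+\cdots+\zeta_m=0 .
$$
It is a $\mathbf P^{m-1}$-bundle over $\mathbf P^{r+1}$, so it is smooth and projective. Its function field is $L_m$, with $z_i=\zeta_i/(\zeta_0y_0^d)$.

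On $V_m$, put $H=\{y_0=0\}$ and $D_i=\{\zeta_i=0\}$ for $0\le i\le m$. These are distinct irreducible divisors, except that $D_0$ is empty when $m=1$. We check that their union has simple normal crossings, working over a standard affine chart of $\mathbf P^{r+1}$.

- Suppose $\zeta_j\ne0$ at the given point, for some $j\ge1$. Use the equation to eliminate $\zeta_j$. The remaining $\zeta_i$ are homogeneous coordinates on the fibre $\mathbf P^{m-1}$, and all the divisors through the point are coordinate hyperplanes.
- Suppose $\zeta_1=\dots=\zeta_m=0$ at the point. Then $g=0$ there, and we may set $\zeta_0=1$. After eliminating $\zeta_m$, the local equations of the divisors through the point are $\zeta_1,\dots,\zeta_{m-1}$, $\ g+\zeta_1+\dots+\zeta_{m-1}$, and possibly $y_0$. Their differentials are independent by (G).

Put $c_m=\sum_{i=1}^m(-q)^{i-1}$. Then
$$
\operatorname{div}(u_m)=\sum_{i=1}^m(-q)^{i-1}D_i-c_mD_0-d\,c_mH. \tag{3}
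$$
In particular, $u_m$ is monomial in every local ring of $V_m$.

*Step 2: exceptional prime divisors.* Let $v$ be a prime divisor of $L_m/k$ whose centre $\eta\in V_m$ has codimension $c\ge2$. Then $\operatorname{trdeg}(\kappa(v)/\kappa(\eta))=c-1$. If $N\mid v(u_m)$, Lemma 2.2 shows that the residue pair is $N$-ruled. So $v\notin\mathcal D$.

*Step 3: divisors on $V_m$.* By Step 2 and condition 1 of Proposition 2.5, every element of $\mathcal D$ is one of the divisors in (3).

Suppose $m\ge2$. Since $c_m\equiv d\equiv1\pmod q$, the multiplicities of $D_0$ and $H$ are not divisible by $N$. Neither are those of $D_1,\dots,D_{m-1}$.

Suppose $m=1$. Then $D_0$ is empty, and $H\simeq\mathbf P^r$ is ruled because $r\ge1$. So $H$ fails condition 2.

In both cases only $D_m$ remains. Its multiplicity is $\pm N$, so it satisfies condition 1. Using the uniformizer $z_m$, its residue pair is $(L_{m-1},u_{m-1})$. By induction this pair is not $N$-ruled. Hence $\mathcal D=\{D_m\}$. ∎

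## 4. Hypersurfaces that are not ruled

We keep $d\ge3$, $q=d-1$ and $r\ge1$. For $m\ge1$, a form $g(y_0,\dots,y_{r+1})$ of degree $d$, and a scalar $t$, put
$$
f_0=g(y)+t\,y_0x_1^q+x_1x_2^q+\cdots+x_{m-1}x_m^q. \tag{4}
$$

**Theorem 4.1.** *Let $\mathcal O$ be a discrete valuation ring with fraction field $K$, valuation $\nu$ and residue field $k$. Let $t\in\mathcal O$ be nonzero, with $\nu(t)$ prime to $q$. Let $g$ be a form of degree $d$ over $\mathcal O$ whose reduction $\bar g$ satisfies (G). Let $f$ be any form of degree $d$ over $\mathcal O$ with*
$$
f\equiv f_0\pmod{t^2}.
$$
*Then $X=\{f=0\}\subset\mathbf P^{r+m+1}_K$ is geometrically integral, and:*

*(a) $X$ is not ruled over $K$;*

*(b) $X$ is not $K$-birational to the generic fibre of a smooth proper $\mathcal O$-scheme.*

*Proof.* Put $e=\nu(t)\ge1$, $N=q^m$ and $n=r+m$. Let $\varpi$ be a uniformizer of $\mathcal O$.

The form $f|_{x=0}$ reduces to $\bar g$. So it defines a smooth hypersurface of positive dimension, and is geometrically irreducible of degree $d$. Hence $f$ is geometrically irreducible.

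We will construct a discrete valuation $w$ of $K(X)$ such that
$$
w|_K=N\nu,\qquad \kappa(w)=L_m,\qquad t_w=u_m\ \text{ in }L_m^*/L_m^{*N}, \tag{5}
$$
where $(L_m,u_m)$ is the pair attached to $\bar g$ in §3.

*Step 1: a weighted Gauss valuation.* Set $y_0=1$, and let
$$
R=K[y_1,\dots,y_{r+1},x_1^{\pm1},\dots,x_m^{\pm1}].
$$
Put $\omega_i=(-1)^iq^{m-i}e$, and define a valuation $W$ on $R$ by
$$
W\Bigl(\sum a_{\alpha\beta}\,y^\alpha x^\beta\Bigr)=\min_{\alpha,\beta}\Bigl(N\nu(a_{\alpha\beta})+\sum_i\beta_i\omega_i\Bigr).
$$
The monomials
$$
z_1=t\,x_1^q,\qquad z_i=x_{i-1}x_i^q\quad(2\le i\le m)
$$
have weight $0$. Substituting $x_{i-1}=z_ix_i^{-q}$ repeatedly into $t=z_1x_1^{-q}$ gives
$$
t=x_m^{(-q)^m}\prod_{i=1}^m z_i^{(-q)^{i-1}}. \tag{6}
$$
Since $W(\varpi)=N$ and $W(x_m)=\pm e$ are coprime, there is a Laurent monomial $\pi$ in $\varpi$ and $x_m$ with $W(\pi)=1$.

We claim that every term $a\,y^\alpha x^\beta$ of weight $j$ can be written as
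$$
\varepsilon\,y^\alpha z^\gamma\pi^j,\qquad \varepsilon\in\mathcal O^*,\quad \gamma\in\mathbf Z^m. \tag{7}
$$
Dividing by $\pi^j$, we may assume $j=0$. After eliminating $x_1,\dots,x_{m-1}$, the term is a unit times $y^\alpha z^\gamma\varpi^ix_m^l$, with $iN+l(-1)^me=0$. So $(i,l)$ is an integer multiple of $(e,-(-q)^m)$. The claim now follows from (6).

Let $B=\{h\in R: W(h)\ge0\}$. By (7),
$$
B=\mathcal O[y,z^{\pm1},\pi],\qquad \pi B=\{h\in R:W(h)>0\},\qquad B[1/\pi]=R.
$$
Distinct monomials $y^\alpha z^\gamma$ are scalar multiples of distinct monomials in $y$ and $x$. Therefore
$$
B/\pi B=k[y_1,\dots,y_{r+1},z_1^{\pm1},\dots,z_m^{\pm1}],
$$
with the displayed variables algebraically independent.

*Step 2: restriction to $X$.* A monomial of degree at most $d$ has weight at least $-d\,q^{m-1}e$. Since $t^2$ divides $f-f_0$,
$$
W(f-f_0)\ge 2q^me-(q+1)q^{m-1}e=(q-1)q^{m-1}e>0.
$$
Thus $f\in B$, and its image in $B/\pi B$ is the prime element
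$$
\bar g(1,y_1,\dots,y_{r+1})+z_1+\cdots+z_m.
$$
So $\mathfrak p=(\pi,f)$ is a prime ideal of the noetherian domain $B$. It has two generators and contains the chain of primes $0\subsetneq(\pi)\subsetneq\mathfrak p$. Hence $B_{\mathfrak p}$ is regular of dimension $2$, with parameters $\pi$ and $f$.

It follows that $B_{\mathfrak p}/(f)$ is a discrete valuation ring with uniformizer $\pi$ and residue field $L_m$. Its fraction field is a localization of $R/(f)$, and so equals $K(X)$. Let $w$ be its valuation.

By (7), $w$ agrees with $W$ on $K^*$ and on $x_m$. In particular $w|_K=N\nu$. By (6),
$$
t\,\pi^{-eN}=\bigl(x_m^{(-1)^m}\pi^{-e}\bigr)^{N}\prod_{i=1}^m z_i^{(-q)^{i-1}},
$$
and the element in parentheses is a $w$-unit. This proves (5).

*Step 3: proof of (a).* We have $\operatorname{trdeg}(L_m/k)=n=\dim X$. If $X$ were ruled, Proposition 2.4 and (5) would show that $(L_m,u_m)$ is $q^m$-ruled over $k$. This contradicts Proposition 3.1.

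*Step 4: proof of (b).* Suppose $K(X)$ is the function field of a smooth proper $\mathcal O$-scheme. The valuation $w$ has a centre on this scheme, lying in the special fibre. Let $A$ be the local ring there, and put $c=\dim A$.

By smoothness, $\varpi$ is part of a regular system of parameters of $A$. So $t$ is monomial in $A$. Since $w(\varpi)=N>1$, we have $c\ge2$. The centre has codimension $c-1$ in the $n$-dimensional special fibre, so $\operatorname{trdeg}(\kappa(w)/\kappa(A))=c-1$. Lemma 2.2 now shows that $(L_m,u_m)$ is $N$-ruled, again contradicting Proposition 3.1. ∎

We also record when (4) is itself smooth.

**Lemma 4.2.** *Work over a field in which $q$ and $t$ are nonzero. If $\{g=0\}$ is smooth and transversal to $y_0=0$, then $\{f_0=0\}$ is smooth.*

*Proof.* Suppose $f_0$ and all its partial derivatives vanish at a vector $(y,x)$ over the algebraic closure. Put $z_1=ty_0x_1^q$ and $z_i=x_{i-1}x_i^q$ for $i\ge2$. Then
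$$
x_m\partial_{x_m}f_0=qz_m,\qquad x_i\partial_{x_i}f_0=qz_i+z_{i+1}\quad(i<m),
$$
so all the $z_i$ vanish.

It follows that $g(y)=0$, that $y_0\,\partial_{y_0}g=0$, and that $\partial_{y_j}g=0$ for $j\ge1$. Smoothness of $\{g=0\}$ forces $y_0=0$. Transversality then forces $y=0$. Finally, the derivatives with respect to $y_0,x_1,\dots,x_{m-1}$ give in turn $x_1=0,\dots,x_m=0$. ∎

## 5. Proofs of Theorems A and B

Take $r=1$ and $m=n-1$. For a residue field $k$, choose
$$
g=\begin{cases}
y_0^d+y_1^d+y_2^d, & \text{if } d\ne0\text{ in }k,\\[2pt]
y_2^d+y_2y_1^{d-1}+y_1y_0^{d-1}, & \text{if } d=0\text{ in }k.
\end{cases} \tag{8}
$$
In both cases the Jacobian criterion shows that $g=0$ is a smooth plane curve over $k$, transversal to $y_0=0$. It has positive genus, so it is not ruled. Thus (G) holds over $k$ and over every extension of $k$.

**Proof of Theorem A.** Let $\mathcal O\subset K$ be the valuation ring, and let $t$ be a uniformizer. The form $f_0$ vanishes at the point $P$ where $x_m=1$ and all other coordinates are $0$.

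Consider the forms $f=f_0+t^2h$, where $h$ is a form of degree $d$ over $\mathcal O$ vanishing at $P$. Since $\mathcal O$ is infinite, these are Zariski dense in the space of all forms of degree $d$ vanishing at $P$. The smooth forms make up a nonempty open subset of that space. So some such $f$ defines a smooth hypersurface through $P$. By Theorem 4.1, it is not ruled over $K$. When $d=3$, it is $K$-unirational by [Ko]. ∎

If $q\neq0$ in $K$, Lemma 4.2 allows us to take $f=f_0$. The assertions about (1) follow from Lemma 4.2 and Theorem 4.1, applied over $\mathbf C((t))$ and $\mathbf Q_p^{\mathrm{ur}}$.

**Proof of Theorem B.** Let $k_0$ be the prime field of $k$, and let $a$ be the vector of all coefficients of $F_0,\dots,F_b$. We prove the assertion whenever these coefficients are algebraically independent over $k_0$. Write $X_a$ for the corresponding hypersurface, which is smooth.

Suppose $X_a$ is ruled over $k(t)$. A birational map to $Y\times\mathbf P^1$ involves only finitely many coefficients. So $X_a$ is ruled over $k_1(t)$ for some finitely generated extension $k_1$ of $k_0(a)$.

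The form (4), with $g$ as in (8), has coefficients in $k_0[t]$ and has degree $1$ in $t$. It therefore corresponds to a coefficient vector $a^0$ over $k_0$. The order of vanishing at $a^0$ is a discrete valuation of $k_0(a)$. Up to normalization, it extends to a discrete valuation of $k_1$. Let $k_2$ be the residue field of this extension.

Take the Gauss extension to $k_1(t)$, whose residue field is $k_2(t)$. The reduction of $X_a$ is the hypersurface $X_{a^0}=\{f_0=0\}$ over $k_2(t)$, which is geometrically integral. The local ring at its generic point is therefore a discrete valuation ring of the function field of $X_a$ over $k_1(t)$.

Proposition 2.4 with $N=1$ shows that $X_{a^0}$ is ruled over $k_2(t)$. This contradicts Theorem 4.1, applied with $\mathcal O=k_2[t]_{(t)}$. ∎

## 6. Stably rational cubics that are not rational

We use three known results.

**(I)** A smooth cubic threefold over an algebraically closed field of characteristic different from $2$ is irrational [CG, Mu].

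**(II)** (Tschinkel–Zhang [TZ, Corollary 4.3].) Let $S$ be a quartic del Pezzo surface over a field $E$ of characteristic $0$. If $S(E)\ne\emptyset$ and $H^1(E',\operatorname{Pic}\bar S)=0$ for every finite extension $E'/E$, then $S$ is stably rational over $E$.

**(III)** (See [CTS, §11.3].) Let $S\to\mathbf P^1_E$ be a smooth projective conic bundle surface with an $E$-point, in characteristic $0$. Let $\Sigma$ be the set of closed points $P$ whose fibre is a pair of conjugate lines, defined over a quadratic extension $E(P)(\sqrt{\delta_P})$. Then
$$
H^1(E,\operatorname{Pic}\bar S)\simeq
\Bigl\{\epsilon\in(\mathbf Z/2)^\Sigma:\ \prod_{P\in\Sigma} N_{E(P)/E}(\delta_P)^{\epsilon_P}\in E^{*2}\Bigr\}\Big/\bigl\langle(1,\dots,1)\bigr\rangle .
$$

We also need a smoothness criterion. In characteristic different from $2$, let $l_1,l_2,c$ be binary forms of degrees $1,1,3$, in two variables other than $y_1,y_2$. If $l_1l_2c$ has five distinct roots, then the cubic surface
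$$
l_1y_1^2+l_2y_2^2+c=0 \tag{9}
$$
is smooth. Indeed, along the line $l_1=l_2=0$, the derivatives with respect to $l_1$ and $l_2$ are $y_1^2$ and $y_2^2$. At a singular point off this line, we would have $l_1y_1=l_2y_2=0$, and hence $c=0$. Then $y_1=y_2=0$, and $c$ would have a multiple root.

The following surfaces come from the proof of [TZ, Proposition 5.1]. We check the statement for arbitrary parameters.

**Lemma 6.1.** *Let $E$ be a field of characteristic $0$, and let $a,\beta\in E$ satisfy $a(4a^6-\beta^2)\ne0$. Then the affine surface*
$$
(\tau-2a)y_1^2+3(\tau+2a)y_2^2=\tau^3-3a^2\tau-\beta
$$
*is stably rational over $E$.*

*Proof.* Put $c(\tau)=\tau^3-3a^2\tau-\beta$. Its discriminant is
$$
\Delta=27(2a^3-\beta)(2a^3+\beta)\ne0,
$$
and $c(\pm2a)\ne0$. By (9), the projective closure $S$ is a smooth cubic surface. It contains an $E$-line at infinity, and projection from this line is the conic bundle $\tau:S\to\mathbf P^1$.

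Contracting the line gives a quartic del Pezzo surface with an $E$-point. The contraction changes the geometric Picard group by a trivial summand $\mathbf Z$. By (II), it suffices to show that $H^1(E',\operatorname{Pic}\bar S)=0$ for every finite extension $E'/E$.

The singular fibres lie over $\pm2a$ and over the roots $\rho_1,\rho_2,\rho_3$ of $c$. The fibres over $2a$ and $-2a$ split after adjoining square roots of
$$
\delta_+=3a(2a^3-\beta)\qquad\text{and}\qquad \delta_-=a(2a^3+\beta),
$$
respectively. The fibre over $\rho_1$ splits after adjoining a square root of
$$
3(4a^2-\rho_1^2)=(\rho_2-\rho_3)^2=\Delta/c'(\rho_1)^2,
$$
and similarly for the other roots.

We apply (III) over $E'$. If $\Delta$ is a square in $E'$, no root of $c$ contributes to $\Sigma$. Otherwise, $c$ has exactly one irreducible factor of odd degree. This factor contributes a point of $\Sigma$, with norm $\Delta$ modulo squares. A quadratic factor, if there is one, has residue field $E'(\sqrt\Delta)$ and does not contribute.

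So the norms in (III) are exactly the non-squares in the list $\Delta,\delta_+,\delta_-$. The product of all three is a square. Since $|\Sigma|\le3$, a nonempty proper subset of $\Sigma$ is a singleton or the complement of a singleton. The product of its norms is therefore not a square. By (III), $H^1(E',\operatorname{Pic}\bar S)=0$. ∎

**Proof of Theorem C.** The equation of $Y_t$ is (4), with $d=3$, $r=3$, $m=n-3$ and
$$
g=y_0^3+(y_4-2y_3)y_1^2+3(y_4+2y_3)y_2^2+3y_3^2y_4-y_4^3 .
$$

*Condition (G).* Work over any field of characteristic different from $2$ and $3$. The section $y_0=0$ of $Z=\{g=0\}$ has the form (9), with the five distinct roots $y_4/y_3=0,\pm2,\pm\sqrt3$. So this section is smooth. Since $\partial_{y_0}g=3y_0^2$, the threefold $Z$ is smooth as well.

Suppose $Z$ were ruled. Over the algebraic closure, it would be birational to $S\times\mathbf P^1$ for a smooth projective surface $S$. A smooth cubic threefold has a unirational parametrization of degree $2$, which is separable here. So $S$ would be separably unirational, and hence rational by Castelnuovo's criterion. Then $Z$ would be rational, contradicting (I).

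Thus (G) holds. By Lemma 4.2, $Y_t$ is smooth. By Theorem 4.1(a), it is not ruled over $K$.

*Stable rationality.* Set $y_0=1$ and $E=K(y_3,x_1,\dots,x_m)$. Then $K(Y_t)$ is the function field over $E$ of the surface in Lemma 6.1, with
$$
\tau=y_4,\qquad a=y_3,\qquad \beta=1+t\,x_1^2+\sum_{i=2}^m x_{i-1}x_i^2 .
$$
Since $\beta$ does not involve $y_3$, we have $a(4a^6-\beta^2)\ne0$. So this surface is stably rational over $E$. As $E$ is purely transcendental over $K$, the cubic $Y_t$ is stably rational over $K$.

*Distinct birational types.* Let $K$ be a number field, and let $p,p'\ge5$ be distinct primes unramified in $K$. Let $\mathcal O$ be the local ring of $K$ at a prime above $p$. Then $p$ is a uniformizer of $\mathcal O$, and $p'$ is a unit. By Lemma 4.2, the equation of $Y_{p'}$ defines a smooth projective $\mathcal O$-scheme. By Theorem 4.1(b), $Y_p$ is not $K$-birational to $Y_{p'}$. ∎

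## References

[Ab] S. Abhyankar, *On the valuations centered in a local domain*, Amer. J. Math. 78 (1956), 321–348.

[BBPZ] C. Böhning, H.-C. Graf von Bothmer, A. Pirutka, Z. Zhang, *Stable irrationality of quartic hypersurfaces*, arXiv:2611.15702.

[CG] C. H. Clemens, P. A. Griffiths, *The intermediate Jacobian of the cubic threefold*, Ann. of Math. 95 (1972), 281–356.

[CKK] L. F. Cavenaghi, L. Katzarkov, M. Kontsevich, *Atoms meet symbols*, arXiv:2509.15831.

[CL] A. Chatzistamatiou, M. Levine, *Torsion orders of complete intersections*, Algebra Number Theory 11 (2017), 1779–1835.

[CT] J.-L. Colliot-Thélène, *Non rationalité stable d'hypersurfaces cubiques sur des corps non algébriquement clos*, Proceedings of the International Colloquium on K-Theory (Mumbai, 2016).

[CTP] J.-L. Colliot-Thélène, A. Pirutka, *Hypersurfaces quartiques de dimension 3 : non-rationalité stable*, Ann. Sci. Éc. Norm. Supér. 49 (2016), 371–397.

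[CTS] J.-L. Colliot-Thélène, A. N. Skorobogatov, *The Brauer–Grothendieck Group*, Springer, 2021.

[EGS] P. Engel, O. de Gaay Fortman, S. Schreieder, *Matroids and the integral Hodge conjecture for abelian varieties*, arXiv:2507.15704.

[Gu] J. Guéré, *On the irrationality of cubic fourfolds*, arXiv:2603.04518.

[Ho] J. Hotchkiss, *The rationality problem for hypersurfaces of degree at least five*, arXiv:2610.10509.

[KKPY] L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, *Birational invariants from Hodge structures and quantum multiplication*, arXiv:2508.05105.

[Ko] J. Kollár, *Unirationality of cubic hypersurfaces*, J. Inst. Math. Jussieu 1 (2002), 467–476.

[KPT] M. Kontsevich, V. Pestun, Yu. Tschinkel, *Equivariant birational geometry and modular symbols*, arXiv:1902.09894.

[KT] A. Kresch, Yu. Tschinkel, *Equivariant birational types and Burnside volume*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 23 (2022), 1013–1052.

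[Ma] T. Matsusaka, *Algebraic deformations of polarized varieties*, Nagoya Math. J. 31 (1968), 185–245.

[Mu] J. P. Murre, *Reduction of the proof of the non-rationality of a non-singular cubic threefold to a result of Mumford*, Compositio Math. 27 (1973), 63–82.

[Oh] J. Ohm, *The ruled residue theorem for simple transcendental extensions of valued fields*, Proc. Amer. Math. Soc. 89 (1983), 16–18.

[TZ] Yu. Tschinkel, Z. Zhang, *Universal torsors over quartic del Pezzo surfaces and stable rationality*, arXiv:2608.20029.
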